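# Order-invariant first-order logic collapses to first-order logic on classes of bounded expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that order-invariant first-order logic has the same expressive power as first-order logic on every class of finite structures of bounded expansion. This settles the open cases of bounded degree, bounded treewidth, planar graphs and excluded minors. More strongly, any two sufficiently equivalent structures in such a class can be linearly ordered so that they remain equivalent. We also show that this fails on a nowhere dense class.

## 1. Introduction

Structures are finite, over a finite relational signature. A first-order (FO) formula with an extra symbol $<$ is *order-invariant on a class* $\mathcal C$ if, on each member of $\mathcal C$, its value does not depend on the linear order interpreting $<$. Gurevich showed that order-invariant FO is more expressive than FO on finite structures (see [17, Theorem 5.3]). A central question is whether this can happen on sparse structures.

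**Previous results.**

- Order-invariant FO is Gaifman-local (Grohe and Schwentick [15]).
- It equals FO on words and trees (Benedikt and Segoufin [4]), on hollow trees [13], and on classes of bounded treedepth [6] or bounded shrubdepth [2].
- It is contained in monadic second-order logic on classes of bounded degree or bounded treewidth [4, 7], and on planar and $K_{3,\ell}$-minor-free graphs (Elberfeld, Frickenschmidt and Grohe [7]).
- On bounded degree, several fragments collapse to FO: the successor-invariant [12], two-variable [3], cluster [11] and local-order-invariant [2] fragments.

The collapse of the full logic on bounded degree and on bounded treewidth has been open since [4]. The bounded-degree case is still listed as open in [2, 11]. The authors of [7] ask for an exact characterisation in place of their upper bound, and for an extension to all classes with an excluded minor.

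**New results.** Write $A\equiv_k B$ if $A$ and $B$ satisfy the same FO sentences of quantifier rank at most $k$.

**Theorem 1.** *Let $\mathcal C$ be a class of structures of bounded expansion. For every $q$ there is a $k$ such that any $A,B\in\mathcal C$ with $A\equiv_k B$ have linear orders with $(A,<_A)\equiv_q(B,<_B)$.*

**Corollary 2.** *On a class $\mathcal C$ of bounded expansion, every formula that is order-invariant on $\mathcal C$ is equivalent to an FO formula without order.*

*Proof.* By Theorem 1, the truth value of an invariant sentence of rank $q$ is constant on each $\equiv_k$-class of $\mathcal C$. There are finitely many such classes, and each is definable. Free variables are handled by marking them with unary predicates. ∎

Classes of bounded degree, classes of bounded treewidth, planar graphs, and classes excluding a minor or a topological minor all have bounded expansion [18]. Corollary 2 therefore answers all the above questions about order-invariant FO. Together with [5], it also shows that each order-invariant sentence can be evaluated in linear time on these classes.

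Bounded expansion cannot be weakened to nowhere denseness in either statement.

**Theorem 3.** *There is a class $\mathcal D$ of locally bounded treewidth, hence nowhere dense, and a sentence that is order-invariant on $\mathcal D$ but not equivalent on $\mathcal D$ to any FO sentence.*

The sentence in Theorem 3 is claimed to be invariant only on $\mathcal D$.

**Outline.** Consider first bounded degree. Cover the structure by boundedly many sets $X_i$ with small components, so that each ball of radius $2^q$ lies in some $X_i$. Sort the vertices by their truncated distances to the complements of the $X_i$. The type of the ordered structure then depends only on the types of the ordered sets $X_i$. These types form a finite aperiodic monoid. So a few components of $X_i$, placed first and last, fix its type *however the other components are ordered*. This leaves enough freedom to treat the next set. Section 3 carries out this argument recursively for bounded expansion.

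The construction uses colourings, orientations and choice functions. Section 4 proves that these can be added to equivalent structures without destroying equivalence.

Placing frequent local patterns at the ends of an order is an idea from [3, 11]. Our recursion through covers is modelled on [14]. The sunflower argument in Section 4 is in the spirit of the switching arguments of [1, 9].

## 2. Preliminaries and the transfer theorem

Graph notions refer to the Gaifman graph $G$. A class has *bounded expansion* if for every $r$ the minors of its graphs with branch sets of radius at most $r$ have bounded average degree. "Definable" means FO-definable uniformly on the class. "Bounded" means bounded independently of the structure.

For a vertex order $\prec$, let $W_r(v)$ be the set of vertices $u$ joined to $v$ by a path of length at most $r$ on which $u$ is $\prec$-least. We use two known facts about a class of bounded expansion.

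**(B1)** There is a nondecreasing function $w$ such that each graph in the class has a single order $\prec$ with $|W_r(v)|\le w(r)$ for all $r$ and $v$ (van den Heuvel and Kierstead [16]).

**(B2)** Suppose each graph carries a bounded number of functions, each mapping every vertex to itself or a neighbour. Adding all edges $\{a,f(g(a))\}$ and $\{f(a),g(a)\}$ preserves bounded expansion. This is the theorem on transitive fraternal augmentations [18].

Call a class *standard* if it has bounded expansion, all relations have arity at most two, and every member has a marked vertex $o$ adjacent to all other vertices. In (B1) we then take $o$ to be least, increasing $w$ by one.

It suffices to prove Theorem 1 for standard classes. Replace each tuple of each relation by a new vertex, linked to the entries by binary relations, and add $o$. This preserves equivalence up to a constant factor in the rank. The original relations are recovered with one quantifier, and orders restrict to the original elements. Bounded expansion is also preserved. In a shallow minor, a branch set consisting of a single tuple vertex has bounded degree. The other branch sets avoiding $o$ yield a shallow minor of the original graph when their tuple vertices are deleted.

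Let $\mathcal C$ be standard and put $d=w(1)$. Let $\eta(x,y)$ be a formula such that every vertex $v$ has some $u$ in its closed neighbourhood $N[v]$ with $\eta(v,u)$. A *decoration* gives each vertex $v$ a colour in $\{0,\dots,6d\}$ and a list $(u_0,\dots,u_{6d})$ of elements of $N[v]$ with $\eta(v,u_0)$. It must satisfy the *edge condition*: the ends of every edge have different colours, and one end lists the other. We view a decoration as an expansion by unary predicates and graphs of unary functions.

**Theorem 4 (transfer).** *For every $k$ there is a $k'$ such that any $A,B\in\mathcal C$ with $A\equiv_{k'}B$ have decorated expansions $A^*\equiv_k B^*$.*

The signature of a decoration does not depend on $k$, so the theorem can be applied repeatedly. It is proved in Section 4.

## 3. Proof of Theorem 1

Fix a standard class with signature $\sigma$, and fix $q\ge1$. In this section $G$ is always the Gaifman graph of the $\sigma$-reduct.

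### 3.1. Permitted expansions

Call a class of expansions *good* if, for some $k$, any two $\equiv_k$-equivalent members have orders making their ordered $\sigma$-reducts $\equiv_q$-equivalent. To prove that a class is good, we may do each of the following finitely often:

- add definable relations, provided the class stays standard;
- split the class according to the truth of a sentence;
- pass to the class of all decorated expansions, by Theorem 4.

A *function* will mean a unary function whose graph is in the current signature. By (B2) we may add compositions of functions. We also add the identity and the constant function $o$. For a finite set $F$ of functions, put $F(a)=\{f(a):f\in F\}$. Juxtaposition, as in $FF$, denotes the set of compositions. We may assume the following whenever needed.

**(P1)** Given $F$, there are a finite set $F^+\supseteq\{\mathrm{id},o\}$ of functions and a definable finite colouring with this property. If distinct $u,v$ are adjacent or lie in a common set $F(a)$, then their colours differ, and $u\in F^+(v)$ or $v\in F^+(u)$.

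To obtain this, add the edges $\{f(a),g(a)\}$ and decorate.

**(P2)** Given a function $f$ and a definable set $Z$, some definable subset of $Z$ contains exactly one element of each nonempty fibre of $f|_Z$.

To obtain this, decorate with $\eta(v,u)$ saying that $u\in Z\cap f^{-1}(v)$ if that set is nonempty.

### 3.2. Pieces

**Lemma 5.** *For every $r$ we may assume that there is a finite set $F\supseteq\emptyset^+$ of functions with the following property. Whenever $G[Z]$ is connected of radius at most $r$, some $u\in Z$ belongs to $F(b)$ for all $b\in Z$.*

*Proof.* The case $r=0$ is trivial. Suppose $F$ works for $r$, and let $G[Z]$ have radius at most $r+1$. Let $Z'$ be the ball of radius $r$ about a centre of $G[Z]$. Choose $u\in Z'$ lying in $F(b')$ for all $b'\in Z'$.

Each $b\in Z$ is equal or adjacent to some $b'\in Z'$, so $b'\in F(b)$ or $b\in F(b')$. In either case $b$ and $u$ lie in a common set $FF(a)$. With $H=(FF)^+$ we get $u\in H(b)$ or $b\in H(u)$. Hence $H(b)$ meets $K=Z\cap H(u)$ for every $b\in Z$.

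The functions in $H^+$ give an arc between any two elements of $K$. Every tournament has a vertex reachable from all others in at most two steps. So $F\cup H^+H^+H$ works for $r+1$. ∎

Take such an $F$ for $r=2^q$. Applying (P1) to $FF$ gives a colouring $\lambda:A\to[p]$ that is injective on $F(a)\cup F(b)$ whenever $a,b$ are equal or adjacent.

Let $X_i$ be the set of $a$ such that $F(a)$ has an element of colour $i$. Call this element $f_i(a)$, and put $f_i(a)=a$ outside $X_i$. For $I\subseteq[p]$ define
$$X_I=\bigcap_{i\in I}X_i,\qquad X_I^-=\{a\in X_I:\lambda(a)\notin I\}.$$
An *$I$-piece* is a nonempty fibre of $(f_i)_{i\in I}$ on $X_I$. The only $\emptyset$-piece is $A$. By the choice of $\lambda$, **no edge joins distinct $I$-pieces**.

For $a\in X_I^-$ and $i\notin I$, let $h_{I,i}(a)$ be the distance in $G[X_I^-]$ from $a$ to $X_I^-\setminus X_i$, truncated at $r+1$. Apply Lemma 5 to the $r$-ball about $a$ in $G[X_I^-]$ and take the colour of $u$. This gives
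$$h_{I,i}(a)=r+1\quad\text{for some }i\notin I.\tag{1}$$

### 3.3. Sorts and gluing

List all pairs $I\subset J\subseteq[p]$ with $|J\setminus I|=1$ as $(I_1,J_1),\dots,(I_N,J_N)$, with $|I_t|$ nonincreasing. Our construction will have one stage for each pair. Define
$$\Phi_0=\{f_1,\dots,f_p,\mathrm{id},o\},\qquad H_t=\{g\circ f_j:g\in\Phi_{t-1}^+,\ j\in J_t\},\qquad \Phi_t=\Phi_{t-1}\cup H_t.$$

The *sort* of an element $a$ records:

1. $\lambda(a)$, the indices $i$ with $a\in X_i$, and the atomic $\sigma$-types of all pairs $(a,f_i(a))$;
2. all values $h_{I,i}(a)$;
3. the truth of all equations $f(a)=g(f'(a))$ with $f,f'\in\Phi_t$, $g\in\Phi_t^+$ and $0\le t\le N$.

There are finitely many sorts, and each is a definable set. The *kernel* of a function is the equivalence relation whose classes are its fibres. By (P1) and item 3, on each sort the kernels of the functions in $\Phi_N$ form a chain under inclusion. After splitting the class, we may assume that the same inclusions between these kernels hold in all structures, on every union of sorts.

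Fix an order of the sorts. From now on, every linear order lists the sorts consecutively in this order. The *type* of a subset of an ordered structure is the $\equiv_q$-class of the induced substructure, in the signature consisting of $\sigma$, $<$ and the sorts. The empty set has its own type.

**Lemma 6 (gluing).** *For fixed $I$, the type of an $I$-piece $Y$ is determined by the sorts meeting $Y$ and the types of the sets $Y\cap X_i$ with $i\notin I$.*

*Proof.* Given two pieces with the same data, we describe a sort-preserving strategy for Duplicator in the $q$-round Ehrenfeucht–Fraïssé game.

An element of $Y$ of colour $i\in I$ equals $f_i(b)$ for every $b\in Y$. It is the only element of its sort in $Y$, and its relations with any $b\in Y$ are determined by sorts. Duplicator answers it with the element of the same sort.

On the remaining elements put
$$\delta(a,b)=\max_{i\notin I}|h_{I,i}(a)-h_{I,i}(b)|.$$
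This pseudometric depends only on sorts and is at most $1$ on edges.

Duplicator runs several auxiliary games. Suppose Spoiler plays $a$ in round $t$. If $a$ is within $\delta$-distance $2^{q-t}$ of an earlier move in an auxiliary game, she answers in that game. Otherwise she takes $i$ as in (1) and starts a new game between the two sets $Y\cap X_i$.

Every move assigned to a game is within distance less than $r$ of its opening move. It therefore has $h_{I,i}>0$ and lies in $X_i$, as required. By induction, after round $t$ moves in different games are at distance more than $2^{q-t}$. Such moves are nonadjacent and have different sorts, which determines their order. So Duplicator wins. ∎

### 3.4. Absorption

Fix a finite set of *tracks* and a finite set of *kinds*, with a set of tracks attached to each kind. A *multi-order* is a finite set of points, each having a kind, together with one linear order for each track. That order is on the points whose kind has the track. The product $MM'$ is the disjoint union with $M$ before $M'$ in every track.

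**Lemma 7.** *For every set $\Gamma$ of kinds there is a multi-order $U_\Gamma$ with kinds in $\Gamma$ such that $U_\Gamma MU_\Gamma\equiv_q U_\Gamma$ for all multi-orders $M$ with kinds in $\Gamma$.*

*Proof.* Composition of strategies shows that the $\equiv_q$-classes of these multi-orders form a finite monoid $\mathsf M$. For $n\ge2^q$ we have $x^n=x^{n+1}$ for all $x\in\mathsf M$, because linear orders of lengths $n$ and $n+1$ are $\equiv_q$-equivalent.

Choose an idempotent $e$ with $|e\mathsf Me|$ least. For $x\in e\mathsf Me$, the idempotent $f=x^n$ satisfies $f\mathsf Mf\subseteq e\mathsf Me$, so these sets are equal. Hence $e=fef=f$, and $x=xe=x^{n+1}=e$. Let $U_\Gamma$ represent $e$. ∎

### 3.5. Plans

A *plan* specifies, on each sort:

- definable equivalence relations $E_0\supseteq\dots\supseteq E_m$, starting with the total relation and ending with equality;
- definable *labels* $c_0,\dots,c_m$, each with values in a fixed finite linear order.

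An *$l$-block* is a class of the relation "$E_l$-equivalent, with the same values of $c_0,\dots,c_{l-1}$". An order *obeys* the plan if, for all $l$, every $l$-block is an interval on which $c_l$ is nondecreasing. Such orders exist: inside each $l$-block, arrange the $(l+1)$-blocks by their value of $c_l$, and recurse.

A plan *forces the types* of a definable family of sets $(Y_a)$ if the type of $Y_a$ is the same in all obeying orders and is a definable function of $a$. We shall find a plan that forces the type of $A$. The forced type is then determined by finitely many sentences, so the class is good.

We modify plans in three ways.

- **Merge.** If $E_l=E_{l+1}$, replace them by one copy with the lexicographic label $(c_l,c_{l+1})$.
- **Insert.** Add a relation at a position compatible with the chain, with a constant label.
- **Refine.** Replace $c_l$ by $(c_l,c)$, where $c$ is constant on each $(l+1)$-block. This changes no block.

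In each case, an order obeying the new plan obeys the old one. So types that have been forced stay forced.

After stage $t$, the plan will satisfy the following on every sort.

**(I1)** Its relations are exactly the kernels of the functions in $\Phi_t$, possibly repeated.

**(I2)** If $E_l$ strictly contains the kernel of $f_i$, then $c_l$ is constant on the fibres of $f_i$.

We start with the kernels of $\Phi_0$ and constant labels. Merging and inserting clearly preserve (I2). Refining does too. If $E_l$ strictly contains the kernel of $f_i$, that kernel occurs later in the chain, and $c_0,\dots,c_l$ are constant on its classes. Each fibre of $f_i$ therefore lies in one $(l+1)$-block.

### 3.6. One stage

Write $(I,J)=(I_t,J_t)$. Stage $t$ forces the types of the sets $Y\cap X_J$, for $I$-pieces $Y$. By the earlier stages and Lemma 6, the types of the $J$-pieces are already forced. This includes the case $J=[p]$, where Lemma 6 needs no earlier stage.

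**Aligning the plan.** Partition $X_J$ into *sectors* according to the truth of the equations $f(a)=g(f'(a))$ with $f,f'\in H_t$ and $g\in\Phi_t^+$. Each sector is a union of sorts. It is also a union of $J$-pieces, since the functions in $H_t$ are constant on these. Distinct sectors thus share no sort and are joined by no edge. It suffices to force the types of $Y\cap Z$ for each sector $Z$.

On $Z$, the kernels of the functions in $H_t$ form a chain $D_0\supseteq\dots\supseteq D_e$. The relation $D_0$ is total. The relation $D_e$ is the kernel of some $f_j$ with $j\in J$, and its classes are the $J$-pieces in $Z$. The nonempty sets $Y\cap Z$ are the classes of one of the $D_l$.

Let $\kappa\subseteq Z$ be a sort and $f\in\Phi_{t-1}$. For some $g\in\Phi_{t-1}^+$, either $f=g\circ f_j$ on $\kappa$ or $f_j=g\circ f$ on $\kappa$. So the kernel of $f$ on $\kappa$ is either one of the $D_l|_\kappa$ or is contained in $D_e|_\kappa$.

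On every sort, merge all repetitions and insert the missing kernels of $\Phi_t$. This establishes (I1). On each sort $\kappa\subseteq Z$, insert further copies, each before the existing copy, so that the chain begins with
$$D_0|_\kappa,\ \dots,\ D_e|_\kappa.$$
By (I2), and because the added copies have constant labels, $c_0,\dots,c_{e-1}$ are constant on each class of $D_e|_\kappa$.

**Forcing.** By downward induction on $l$, we force the types of the $D_l$-classes expanded by predicates for the labels $c_0,\dots,c_{l-1}$. For $l=e$ this already holds, because within a $J$-piece these labels depend only on the sort.

Assume it holds for $l+1$, and let $V$ be a $D_l$-class. Call the $D_{l+1}$-classes in $V$ its *parts*. The *kind* of a part is its forced expanded type. The *track* of $a$ is
$$(\text{sort of }a,\ c_0(a),\dots,c_l(a)).$$
The kind of a part determines which tracks it meets.

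An obeying order lists $V$ lexicographically by track. Within a track, the elements of one part form an $(l+1)$-block, hence an interval. The order therefore induces a multi-order $M(V)$ whose points are the parts.

No edge joins distinct parts, so the $\equiv_q$-class of $M(V)$ determines the expanded type of $V$. Indeed, Duplicator chooses a part by her strategy on the multi-orders, and then an element by her strategy between two parts of the same kind.

Let $b\ge1$ bound the sizes of all the $U_\Gamma$. Apply (P2) boundedly many times to the function with kernel $D_l$, each time choosing an element in a part of a given kind not chosen before. In this way we definably number, inside every $V$, either $2b$ parts of each kind or all of them if there are fewer.

Let $\Gamma$ be the set of kinds occurring at least $2b$ times in $V$. Arrange the parts of the other kinds into a multi-order $R$, ordering each track by kind and then by number. From the numbered parts with kinds in $\Gamma$, form two disjoint copies of $U_\Gamma$ by a fixed rule. Consider the arrangement
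$$R\;\,U_\Gamma\;*\;U_\Gamma,$$
where all remaining parts share the position $*$. Let $c(a)$ be the position of the part of $a$ in the track of $a$. This label is definable, has bounded range, and is constant on $(l+1)$-blocks. Refine $c_l$ by $c$.

Every obeying order now gives
$$M(V)=R\,U_\Gamma\,M\,U_\Gamma\equiv_q R\,U_\Gamma$$
for some $M$ with kinds in $\Gamma$. The right side depends only on the numbers of parts of each kind, counted up to $2b$. These numbers are definable, so the type of $V$ is forced. This completes the induction and the stage.

After the last stage, Lemma 6 with $I=\emptyset$ shows that the type of $A$ is forced. This proves Theorem 1, given Theorem 4. ∎

## 4. Proof of the transfer theorem

We impose successive levels of requirements on decorations, until each relevant FO property is witnessed by a bounded configuration. We also show that such a configuration can always be completed. The order $\prec$ from (B1) is not definable. It is used in the proofs, but never in the definition of a configuration.

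### 4.1. Tokens and solutions

A *token* has a level $j\ge0$. It consists of a symbol, from a finite set depending on $j$, and a tuple of vertices whose length is fixed by the symbol. The entries form its *support*. A specified nonempty connected subset of the support is its *body*, and every other vertex of the support has a neighbour in the body. A token also has a *content*, which is a set of tokens of lower level with bodies inside its own.

A token of level $0$ is a vertex $v$ with a colour and a list, as in a decoration. Its body is $\{v\}$. At each level $j\ge1$ there is a *blank* token at each vertex $v$, with body and support $\{v\}$. Level-$0$ tokens and blanks have empty content.

Two distinct tokens *conflict* if they have the same level and their bodies meet, or if they are level-$0$ tokens violating the edge condition. A *pattern* is a conflict-free set of tokens that includes the content of each of its members. Its *cover* is the union of its bodies. It *colours* the vertices at which it has a level-$0$ token.

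The remaining tokens are defined by recursion on the level. Level $j\ge1$ is specified by positive integers $r_j,s_j,m_j$ and a finite set $\mathcal T_j$ of *templates*. Put $\ell_0=1$ and $\ell_j=r_j+s_j$. We require $r_j\ge2\ell_{j-1}$, and set
$$w_j=w(2\ell_j),\quad N_j=|\mathcal T_j|\,w_j^{s_j},\quad K_j=\sum_{i=1}^jN_im_is_i,\quad T_j=m_j+w_j(1+2^{j+2}K_j).$$

A template $\tau\in\mathcal T_j$ consists of:

- disjoint tuples of variables $\bar x,\bar y,\bar z$, at most $s_j$ in total, with $\bar x$ and $\bar z$ nonempty;
- a formula $\chi(\bar x,\bar z)$ in the undecorated signature;
- a colour for each variable of $\bar z$, called the *guard*;
- a set of expressions, each a token symbol of level below $j$ applied to variables from $\bar x\bar z$.

A *request* is a pair $(\tau,\bar s)$, where $\bar s$ assigns distinct vertices to $\bar z$. We call $\bar s$ its *boundary*. A *token for this request* has symbol $\tau$ and a tuple $\bar c\bar b\bar s$ of distinct vertices assigned to $\bar x\bar y\bar z$. Its *core* is $\bar c$ and its body is $\bar c\bar b$. Its *zone* is the $r_j$-neighbourhood of $\bar c$ in $G-\bar s$. It must satisfy three conditions.

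**(T1)** $\chi(\bar c,\bar s)$ holds. The body is connected, lies in the zone, and contains a neighbour of every boundary vertex.

**(T2)** The expressions evaluate to a pattern $\Delta$, the content, whose cover lies in the core. If $\Delta$ colours a neighbour $v$ of a boundary vertex $u$, then $v$ lists $u$ and its colour differs from the guard colour of $u$.

**(T3)** $\Delta$ is $(j-1)$-closed over $\bar s$ with the guard colours, as defined below.

Tokens for one request are *independent* if their zones are pairwise disjoint. A request of level $j$ is a *task* if it has $2T_j$ independent tokens. A pattern *settles* the task if it colours the whole boundary and, in case these colours agree with the guard, contains $m_j$ independent tokens for it.

Let $P$ be a pattern of tokens of level at most $j$. Let $S$ be a set of vertices outside its cover, with given colours. Then $P$ is *$j$-closed over $S$* if the following hold.

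**(C1)** $P$ colours every vertex outside $S$ that has more than $5d$ neighbours in the cover of $P$.

**(C2)** Suppose a task of level $i\le j$ has a boundary vertex outside $S$, and has $T_i$ independent tokens whose zones avoid $S$ and meet the cover of $P$. Then $P$, together with the colours on $S$, settles this task.

For $S=\emptyset$ we just say *$j$-closed*. Condition (T3) refers only to lower levels, so the recursion is well founded. By induction, tokens, tasks and closed patterns of bounded size are definable in the undecorated structure. Here a bounded set of tokens is coded by a tuple listing its support and one of finitely many *shapes*.

A *$j$-solution* is a pattern of tokens of level at most $j$ such that:

- every vertex lies in the body of a token of each level $0,\dots,j$;
- every task of level at most $j$ is settled.

Its level-$0$ tokens form a decoration. Deleting the top level of a $(j+1)$-solution leaves a $j$-solution.

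### 4.2. Closure and extension

The *owner* of a request is its $\prec$-greatest boundary vertex. A token for it is *late* if its whole zone comes after the owner. For level $j$ we record three facts.

**(a)** Each boundary vertex reaches each zone vertex by a path of length at most $\ell_j$ whose other vertices lie in the zone. This follows from (T1).

**(b)** Among independent tokens for a request with owner $v$, at most $w_j$ are not late. Indeed, by (a), the least vertex of each such zone lies in $W_{\ell_j}(v)$.

**(c)** Each vertex $v$ owns at most $N_j$ tasks. Indeed, a task has a late token by (b), and paths through its body show that the boundary lies in $W_{\ell_j}(v)$.

**Lemma 8 (closure).** *Every subset $P_0$ of a $j$-solution $\alpha$ is contained in a $j$-closed pattern $P\subseteq\alpha$ whose size is bounded in terms of $|P_0|$.*

*Proof.* Add the contents of the tokens in $P_0$, and let $X_0$ be the cover. While (C1) or (C2) fails, repair the failure by adding tokens of $\alpha$ and their contents. A repair of (C1) adds at most one vertex to the cover. Settling a task of level $i$ adds at most $m_is_i$. Let $X$ be the final cover.

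A vertex repaired under (C1) has more than $4d$ later neighbours in $X$. Each vertex has at most $d$ earlier neighbours. So there are at most $|X|/4$ such repairs.

Suppose $v$ owns a repaired task of level $i$. By (a) and (b), $v\in W_{\ell_i}(x)$ for at least $T_i-w_i$ vertices $x\in X$. So there are at most $w_i|X|/(T_i-w_i)$ such owners. By (c), these repairs add at most
$$\frac{N_im_is_i\,w_i}{T_i-w_i}\,|X|\le2^{-i-2}|X|$$
vertices. Altogether $|X|\le|X_0|+|X|/2$. Finally, $|P|\le(j+1)|X|$. ∎

**Lemma 9 (extension).** *Every $j$-closed pattern $P_0$ extends to a $j$-solution.*

*Proof.* An *insertion* of level $i$ adds a late token of level $i$ together with its content. Its *footprint* is the cover of the content. We regard $P_0$ as the content of an initial insertion of level $j+1$ with empty boundary.

Process the vertices $v$ in the order $\prec$. First colour $v$ if it is uncoloured. Then go through the tasks owned by $v$ in order of increasing level. For each unsettled task of level $i$, insert $m_i$ independent late tokens, subject to this rule:

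> $(*)$ The zone of a token inserted at level $i$ avoids all earlier footprints, and the bodies of all earlier inserted tokens of level at most $i$.

We show that each step is possible and creates no conflict.

*Separation.* Let $0\le i\le j$. When step $v$ begins, at most one insertion of level above $i$ has its footprint within distance $\ell_i$ of $v$ in $G[\{u:u\succeq v\}]$. Otherwise two such footprints are joined in this graph by a path of length at most $2\ell_i$. The later of the two insertions has its boundary before $v$ and has zone radius at least $2\ell_i$. Its zone then meets the other footprint, contrary to $(*)$.

*Colouring $v$.* Suppose $v$ is uncoloured. It has at most $d$ earlier neighbours. Its coloured later neighbours lie in footprints, hence in a single footprint by separation. By (C1) there are at most $5d$ of them. Give $v$ a colour not used by these at most $6d$ neighbours, list them all, and choose $u_0$ with $\eta(v,u_0)$.

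*Settling a task.* Consider an unsettled task of level $i$ owned by $v$. Its boundary is coloured, so the colours agree with its guard. Take $2T_i$ independent tokens for it, and discard the at most $w_i$ that are not late.

Suppose an earlier inserted token of level at most $i$ has a body meeting a remaining zone. By (a) and lateness, its owner lies in $W_{2\ell_i}(v)$. By (c), all such bodies together have at most $w_iK_i$ vertices. Discard the tokens whose zones meet them. This also deals with the footprints of those insertions.

Insertions of level above $i$ were all made before step $v$. By separation and (a), at most one of their footprints meets the remaining zones. The boundary of that insertion precedes $v$, so it omits $v$ and avoids these zones. Its guard agrees with the actual colours. Since our task is unsettled, (C2) shows that this footprint meets fewer than $T_i$ of the zones. Discard those tokens too.

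At least $T_i-w_i-w_iK_i\ge m_i$ tokens remain. Insert $m_i$ of them. Rule $(*)$ holds. By $(*)$ and lateness, each new zone avoids the bodies of all existing tokens of level at most $i$. So no two bodies of equal level meet. Moreover, every previously coloured neighbour of a new core is a boundary vertex, and there (T2) gives the edge condition.

After the last vertex, add blanks wherever a vertex is uncovered at some level. ∎

### 4.3. Certificates

Call a formula $\varphi(\bar x)$ about decorated structures *$j$-certifiable* if the following holds. There is a family of bounded sets of tokens of level at most $j$, called *certificates for $\bar a$*, that is definable from $\bar a$ in the undecorated structure. For every $j$-solution $\alpha$, its decoration satisfies $\varphi(\bar a)$ exactly when $\alpha$ contains a certificate for $\bar a$.

Atomic formulas are $0$-certifiable. Certifiability is preserved by conjunction, existential quantification and the addition of further levels. By Lemma 8 we may assume that certificates are $j$-closed patterns: use all $j$-closed patterns of a suitable bounded size that contain an old certificate.

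To handle negation we use the following form of locality.

**(L)** *Fix $k$ and a bound on tuple lengths. There is a $k^*$ with this property. Let $\bar c,\bar c',\bar e$ avoid $\bar s$. Suppose $\bar c\bar s$ and $\bar c'\bar s$ have the same rank-$k^*$ type, and $\bar e$ is at distance more than $7^k$ from both $\bar c$ and $\bar c'$ in $G-\bar s$. Then $\bar c\bar e\bar s$ and $\bar c'\bar e\bar s$ have the same rank-$k$ type.*

To see this, delete $\bar s$ and record the relations to its entries by unary predicates. Formulas translate without increase of rank. Now apply Gaifman's theorem [10], whose radius $(7^k-1)/2$ does not depend on the signature, and composition of types for disjoint unions.

**Lemma 10 (negation).** *If $\varphi(\bar x)$ is $j$-certifiable, then level $j+1$ can be specified so that $\neg\varphi$ is $(j+1)$-certifiable.*

*Proof.* Let the certificates be $j$-closed, with supports of size at most $n\ge1$, and defined by formulas of rank at most $k$. Put
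$$r=r_{j+1}=\max(7^k,2\ell_j),\qquad h=n\,w(2r),$$
$$s_{j+1}=(n+h)(r+1),\qquad m_{j+1}=n+h+|\bar x|+1.$$
Take $k^*$ from (L) for tuples of length at most $m_{j+1}$. Let $\mathcal T_{j+1}$ consist of all templates with at most $s_{j+1}$ variables whose formula describes a complete rank-$k^*$ type.

Let $M$ be a sufficiently large constant. A *refutation* for $\bar a$ is a set of at most $(j+1)hM$ tokens of level at most $j$ that is in conflict with every certificate for $\bar a$. Refutations are definable, and no solution contains both a refutation and a certificate. It remains to show that a $(j+1)$-solution $\alpha$ containing no refutation for $\bar a$ contains a certificate for $\bar a$. The refutations then certify $\neg\varphi$.

**Step 1: a sunflower.** For a vertex set $D$, let $\alpha_D$ consist of the tokens of $\alpha$ of level at most $j$ whose bodies meet $D$. It has at most $(j+1)|D|$ members. For a certificate $P$, put
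$$D(P)=\{o\}\cup\bigcup_{v\in\operatorname{supp}P}W_{2r}(v).$$
This set has size at most $h$, since $o$ lies in every $W_{2r}(v)$. As $\alpha$ contains no refutation, we can choose certificates $P_1,\dots,P_M$ so that $P_t$ has no conflict with $\alpha_{D(P_1)\cup\dots\cup D(P_{t-1})}$.

By the Erdős–Rado sunflower lemma, pass to a subsequence in which any two of the sets $D(P_t)$ intersect in the same set $S$. We can make this subsequence as long as we wish by increasing $M$. The number of indices discarded below is bounded independently of $M$, so some index will survive.

Discard the first index. Each remaining $P_t$ has no conflict with $\alpha_S$. Since $\alpha$ covers $S$ at every level, each token of $P_t$ whose body meets $S$ belongs to $\alpha_S$.

Let $Z_t$ be the $r$-neighbourhood of $\operatorname{supp}P_t\setminus S$ in $G-S$. These sets are pairwise disjoint. Otherwise a path of length at most $2r$ in $G-S$ would join two supports, and its least vertex would lie in $S$. Discard the indices for which $Z_t$ meets $\bar a$ or the support of $\alpha_S$. For every remaining $t$ we have:

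> $(\dagger)$ A token of $P_t$ whose body meets $S$ belongs to $\alpha$ and has its support inside $S$.

**Step 2: clusters give tokens.** Fix a remaining $t$. Join two vertices of $\operatorname{supp}P_t\setminus S$ if their distance in $G-S$ is at most $r$, and call the resulting components *clusters*. For a cluster $C$, define:

- $Z_C$, its $r$-neighbourhood in $G-S$;
- $\bar s_C$, the vertices of $S$ with a neighbour in $Z_C$, which include $o$;
- $\Delta_C$, the set of tokens of $P_t$ with body in $C$.

Then $Z_C$ is also the $r$-neighbourhood of $C$ in $G-\bar s_C$, and $Z_C\cap\operatorname{supp}P_t=C$. Bodies are connected, so each token of $P_t$ whose body avoids $S$ lies in some $\Delta_C$ and has support in $C\cup\bar s_C$. Together with $(\dagger)$, this shows that every token of $P_t$ whose support meets $C$ lies in $\Delta_C$.

We form a token of level $j+1$ with core $C$, boundary $\bar s_C$ and content $\Delta_C$. Its formula is the rank-$k^*$ type of the core and boundary. Its guard is the colouring of $\bar s_C$ in $\alpha$. For its body, add paths of length at most $r$ inside $Z_C$ that connect $C$ and reach a neighbour of each boundary vertex. At most $s_{j+1}$ vertices are used, and (T1) holds.

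For (T2), note that $\Delta_C$ is a pattern. Let $v\in C$ be coloured by it and adjacent to $u\in\bar s_C$. There is no conflict with the level-$0$ token of $\alpha$ at $u$. That token does not list $v$, because $Z_t$ avoids the support of $\alpha_S$. So $v$ lists $u$, and their colours differ.

For (C1) in (T3), take a vertex outside $\bar s_C$ with more than $5d$ neighbours in the cover of $\Delta_C$. It lies in $Z_C$ and is coloured by the closed pattern $P_t$. So it lies in $C$ and is coloured by $\Delta_C$.

For (C2), take a task satisfying its hypothesis for $\Delta_C$ over $\bar s_C$. It is settled by $P_t$. By (a), each of its boundary vertices outside $\bar s_C$ lies in $Z_C$, hence in $C$. Its boundary vertices in $\bar s_C$ have the same colours in $P_t$ and $\alpha$. At least one boundary vertex lies in $C$, so all tokens of $P_t$ for this task lie in $\Delta_C$. Thus $\Delta_C$ and the guard settle it.

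We have obtained a token with zone $Z_C$. Call its request $\rho_C$.

**Step 3: moving the clusters into $\alpha$.** There are boundedly many requests with boundary in $S$, and tokens coming from different indices $t$ have disjoint zones. A request that is not a task therefore arises from fewer than $2T_{j+1}$ indices. Discard all indices giving such a request, and fix a surviving $t$. Every $\rho_C$ is now a task whose guard agrees with $\alpha$. So $\alpha$ contains $m_{j+1}$ independent tokens for it.

Start with a tuple listing $\bar a$, $S$ and all clusters. We replace the clusters one at a time, maintaining this invariant: for each unreplaced cluster $C$, all entries other than those of $C$ avoid $Z_C$. This holds initially.

To replace $C$, let $\bar e$ list the current entries outside $C\cup\bar s_C$. There are fewer than $m_{j+1}$ of them. So some token of $\alpha$ for $\rho_C$ has a zone avoiding $\bar e$. Replace $C$ by its core $C'$. By (L), the rank-$k$ type of the whole tuple is unchanged. The new zone avoids $S$ and the other unreplaced clusters. Hence $C'$ is at distance more than $r$ from those clusters in $G-S$, and the invariant persists.

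The final tuple defines a certificate for $\bar a$ with the same shape as $P_t$. Each of its tokens either is unchanged and lies in $\alpha$ by $(\dagger)$, or belongs to the content of a token of $\alpha$. So $\alpha$ contains this certificate. ∎

**Proof of Theorem 4.** Take finitely many sentences describing the $\equiv_k$-classes of decorated structures. Applying Lemma 10 once for each negation, we find a $j$ for which all of them are $j$-certifiable, with $j$-closed certificates. For each of them, the existence of a certificate is expressed by an undecorated sentence. Let $k'$ bound the ranks of these sentences.

Let $A\equiv_{k'}B$. The empty pattern is $j$-closed, so $A$ has a $j$-solution by Lemma 9. This solution contains a certificate for the $\equiv_k$-class of its decoration. Hence $B$ has a certificate for the same class. By Lemma 9 it extends to a $j$-solution on $B$, whose decoration lies in that class. ∎

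## 5. Proof of Theorem 3

We use the random ordering method of Nešetřil and Rödl [19]. Fix $n\ge3$. For some $\varepsilon>0$ and arbitrarily large $N$, there is an $n$-uniform hypergraph on $N$ vertices with girth greater than $n$ and at least $N^{1+\varepsilon}$ edges [8, 19]. Repeatedly delete vertices of degree below $N^\varepsilon/2$, with their edges. At least $N^{1+\varepsilon}/2$ edges remain. Let $V_n$ be the remaining vertex set.

Turn each edge into a tuple $(v_1,\dots,v_n)$, uniformly and independently at random. Given a linear order on $V_n$, call a tuple *alternating* if $v_1<v_2>v_3<\cdots$. The probability that some order has no alternating tuple is at most
$$N!\,(1-1/n!)^{N^{1+\varepsilon}/2}=o(1).$$
By Chernoff's bound, with probability $1-o(1)$ every vertex occurs in every position at least $n$ times. Fix an outcome where this holds and every order has an alternating tuple.

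Build $A_n$ from $V_n$ by adding a *fan* for each tuple. The fan is a directed path $p_1\to\dots\to p_n$ together with a hub joined to every $p_i$. Join $p_i$ to $v_i$, and use a different relation for each of the three kinds of edge. Put $\mathcal D=\{A_n:n\ge3\}$.

For fixed $r$ and large $n$, every cycle in an $r$-ball of $A_n$ lies inside one fan, so the ball has treewidth at most two. Thus $\mathcal D$ has locally bounded treewidth.

An FO sentence with order can say that some hub has an alternating tuple whose last step is an ascent. In every order on $A_n$, this holds exactly when $n$ is even.

It remains to show that each FO sentence without order has an eventually constant truth value on the $A_n$. By Łoś's theorem, it suffices to show that all their nonprincipal ultraproducts are isomorphic. Recall that an infinite ultraproduct of countably many finite sets has the cardinality $\mathfrak c$ of the continuum.

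In such an ultraproduct, each fan consists of a hub, a forward ray, a backward ray and $\mathfrak c$ two-way infinite paths. Up to isomorphism, a fan with a marked path vertex is determined by the position of that vertex: a given place on one of the rays, or anywhere on a two-way infinite path. Each element of the ultraproduct $V$ of the sets $V_n$ is attached to $\mathfrak c$ fans in each such position.

By the girth condition, the incidence graph between $V$ and the fans is a forest. Any two connected components are therefore isomorphic, by building an isomorphism outwards from an element of $V$. There are $\mathfrak c$ components, because the girth and degree conditions give $n$ vertices of $A_n$ whose mutual distances tend to infinity with $n$. This determines the ultraproduct up to isomorphism. ∎
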